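\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\mods}{\mathsf{mod}}
\DeclareMathOperator{\proj}{\mathsf{proj}}
\DeclareMathOperator{\Rep}{\mathsf{Rep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{\mathsf{rk}}
\newcommand{\J}{\mathsf J}
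\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathsf M}
\newcommand{\N}{\mathsf N}
\newcommand{\B}{\mathfrak B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{Edge subdivisions and $g$-vector fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $g$-vector fan of every $\tau$-tilting finite algebra is obtained from the fan of coordinate orthants by a sequence of edge subdivisions. For an arbitrary finite-dimensional algebra, every finite part of the $g$-vector fan can be reached in this way. As a consequence, the conjectures of Gal and of Nevo--Petersen hold for the complex of support $\tau$-rigid objects of any $\tau$-tilting finite algebra, and we obtain sharp bounds for the number of support $\tau$-tilting modules in terms of the number of bricks. We also deduce, without case analysis, that the permutohedron of every Weyl group is a $2$-truncated cube.
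\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Lambda$ be a finite-dimensional algebra over a field $K$, with $n$ simple modules. The $\tau$-tilting theory of Adachi--Iyama--Reiten~\cite{air} attaches to $\Lambda$ a fan $\Sigma(\Lambda)$ in $\R^n$, its \emph{$g$-vector fan}~\cite{dij}. The cones correspond to the basic support $\tau$-rigid objects, and crossing a wall between two maximal cones is mutation. By Jasso's reduction~\cite{jasso}, the link of the cone of an object $U$ describes the $\tau$-tilting theory of the $\tau$-perpendicular category $\J(U)$. Iterating this reduction produces the $\tau$-exceptional sequences of Buan--Marsh~\cite{bm}, whose mutation was introduced by Buan--Hanson--Marsh~\cite{bhm}.

The algebra is \emph{$\tau$-tilting finite} if $\Sigma(\Lambda)$ is finite. The fans arising in this way include the cluster fans of finite type and the Coxeter fans of Weyl groups. In rank two the shape of the fan is understood. This underlies the description of mutation orbits in~\cite{bhm}, and Aoki--Higashitani--Iyama--Kase--Mizuno~\cite{ahikm2} have classified the finite $g$-vector fans of rank two. In higher rank, a finite $g$-vector fan is known to define a shellable sphere~\cite{dij} and to be the normal fan of a polytope~\cite{fei,ahikm1}. These results do not say how the fan is built.

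Our main result is that a single elementary move always suffices. If $u$ and $v$ generate a two-dimensional cone of a fan, the corresponding \emph{edge subdivision} inserts the ray through $u+v$ and cuts in two every cone containing both $u$ and $v$.

\begin{theorem}[Theorem~\ref{thm:finite}]\label{thm:finite_intro}
If $\Lambda$ is $\tau$-tilting finite, then $\Sigma(\Lambda)$ is obtained from the fan of coordinate orthants by a sequence of edge subdivisions. More generally, it is obtained in this way from $\Sigma(\Lambda/I)$, for any ideal $I\subseteq\rad\Lambda$.
\end{theorem}

Thus the toric variety of $\Sigma(\Lambda)$ is an iterated blow-up of $(\mathbb P^1)^n$ along smooth invariant centres of codimension two. The associated simple polytope arises from a cube by successively cutting off faces of codimension two, so it is a \emph{$2$-truncated cube} in the sense of Buchstaber--Volodin~\cite{bv}. Theorem~\ref{thm:finite_intro} comes from a statement which needs no finiteness assumption.

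\begin{theorem}[Theorem~\ref{thm:general}]\label{thm:general_intro}
For any finite-dimensional algebra $\Lambda$, every finite set of cones of $\Sigma(\Lambda)$ is contained in a fan obtained from the fan of coordinate orthants by a sequence of edge subdivisions.
\end{theorem}

In the $\tau$-tilting finite case, and over an algebraically closed field, each subdivision is realised by a triangle of indecomposable two-term presilting complexes (Theorem~\ref{thm:triangles}). This is a counterpart of Schofield's inductive construction of exceptional modules over hereditary algebras~\cite{sch,rin}.

We apply Theorem~\ref{thm:finite_intro} to the enumeration of $\tau$-perpendicular categories. For $\Lambda$ $\tau$-tilting finite, let $h_\Lambda(t)=\sum_{\W}t^{\rk \W}$, summed over the $\tau$-perpendicular (equivalently, wide) subcategories of $\mods\Lambda$. This is the $h$-polynomial of the sphere defined by $\Sigma(\Lambda)$~\cite{ahikm1}. It is therefore palindromic, and there are unique integers $\gamma_j(\Lambda)$ with
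\[
h_\Lambda(t)=\sum_{0\le j\le n/2}\gamma_j(\Lambda)\,t^j(1+t)^{n-2j}.
\]
The sphere in question is flag, because $\tau$-rigidity is a pairwise condition. Gal~\cite{gal} conjectured that the numbers $\gamma_j$ of a flag sphere are non-negative. Nevo--Petersen~\cite{np} conjectured that they are the face numbers of a simplicial complex, and asked whether this complex can be chosen to be flag. We obtain all of this for $\tau$-tilting finite algebras.

\begin{theorem}[Theorem~\ref{thm:gamma}]\label{thm:gamma_intro}
Let $\Lambda$ be $\tau$-tilting finite. There is a graph on the set of indecomposable non-projective $\tau$-rigid modules which has exactly $\gamma_j(\Lambda)$ cliques of size $j$, for every $j$. In particular $\gamma_j(\Lambda)\ge0$. Moreover, no $\gamma_j$ increases on passing to a factor algebra or to a $\tau$-perpendicular category.
\end{theorem}

\begin{corollary}[Corollary~\ref{cor:bounds}]
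Let $\Lambda$ be $\tau$-tilting finite of rank $n\ge2$, with $m$ non-simple bricks, and let $d=\lfloor n/2\rfloor$. Then the number of basic support $\tau$-tilting modules lies between $2^n(1+m/4)$ and $2^n(1+m/(4d))^d$. The lower bound is attained for all $n$ and $m$, and the upper bound whenever $d$ divides $m$.
\end{corollary}

Taking $\Lambda$ to be a preprojective algebra gives a statement in which algebras no longer appear.

\begin{corollary}[Corollary~\ref{cor:weyl}]\label{cor:weyl_intro}
The Coxeter fan of a finite Weyl group, and its restriction to any intersection of reflecting hyperplanes, is obtained from a fan of orthants by edge subdivisions. Hence its $\gamma$-vector counts the cliques of a graph.
\end{corollary}

Several special cases were known. Flag nestohedra, which include the permutohedra and associahedra of type $A$, are $2$-truncated cubes~\cite{bv}. Gorsky~\cite{gor} proved the same for all generalised associahedra using subword complexes, and this covers the combinatorial content of Theorem~\ref{thm:finite_intro} for hereditary algebras and $I=\rad\Lambda$. For Coxeter complexes, non-negativity of the $\gamma$-vector was established type by type (see~\cite{ste} and the survey~\cite{ath}), as was the conjecture of Nevo--Petersen~\cite{np}. Leung--Reiner~\cite{lr} gave a uniform argument for the coefficient $\gamma_{n/2}$, valid for locally convex fans. We are not aware of an earlier case-free treatment of the whole $\gamma$-vector for Weyl groups. The passage from edge subdivisions to a graph is due to Aisbett and Volodin~\cite{av}.

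The tool for proving Theorems~\ref{thm:finite_intro} and~\ref{thm:general_intro} is the reduction algorithm for matrix problems used by Drozd~\cite{dro}, in a form close to that of Crawley-Boevey~\cite{cb}. Such reductions were applied to complexes without self-extensions by Bautista--P\'erez~\cite{bp}. What we add is to reduce many rigid objects simultaneously and to record their supports in one fan. Rigidity rules out the reduction of a loop, and the remaining steps change the fan only by edge subdivisions.

We do not determine which sequences of edge subdivisions end in a $g$-vector fan. Our method also says nothing about flag spheres in general, or about non-crystallographic Coxeter groups.

Section~\ref{sec:fans} contains background, and Section~\ref{sec:bimodule} gives a self-contained account of the reductions. The main theorems are proved in Section~\ref{sec:main} and applied in Section~\ref{sec:counting}. We end with examples in Section~\ref{sec:examples}.

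\section{Fans and support \texorpdfstring{$\tau$}{tau}-rigid objects}\label{sec:fans}

\subsection{Edge subdivisions}

In this paper, a \emph{cone} is the set $\cone(F)$ of non-negative real combinations of a subset $F$ of a basis of $\Z^n$. The elements of $F$ are determined by the cone and are called its \emph{generators}. A \emph{fan} is a set of cones which is closed under taking faces and in which any two cones meet in a common face. We identify a fan with the simplicial complex formed by the generating sets of its cones, and accordingly call the two-dimensional cones \emph{edges}. A fan is \emph{complete} if its cones cover $\R^n$. The \emph{orthant fan} consists of the $2^n$ coordinate orthants and their faces.

\begin{definition}
Let $\cone(u,v)$ be an edge of a fan $\Sigma$. The \emph{edge subdivision} of $\Sigma$ at this edge is the fan obtained by replacing each cone of the form $\cone(u,v,R)$, where $R$ denotes the remaining generators, by the three cones
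\[
\cone(u,u+v,R),\qquad \cone(u+v,R),\qquad \cone(u+v,v,R).
\]
\end{definition}

The next lemma is a form of the Euclidean algorithm.

\begin{lemma}\label{lem:euclid}
Let $\sigma=\cone(u,v)$ be an edge of a fan $\Sigma$, and let $\Theta$ be a finite fan whose cones lie in $\sigma$. Then there is a fan $\Sigma'$, obtained from $\Sigma$ by edge subdivisions, such that the following hold.
\begin{itemize}
\item[(a)] Every cone of $\Sigma$ not having $\sigma$ as a face belongs to $\Sigma'$.
\item[(b)] If $\cone(u,v,R)\in\Sigma$ and $\cone(F)\in\Theta$, then $\cone(F,R)\in\Sigma'$.
\end{itemize}
\end{lemma}

\begin{proof}
As long as some edge $\cone(p,q)\subseteq\sigma$ of the current fan has a generator of $\Theta$ in its relative interior, we subdivide that edge. For such a generator $\alpha p+\beta q$, the sum of its coordinates in the cone containing it drops from $\alpha+\beta$ to $\max(\alpha,\beta)$. For the other generators of $\Theta$ this sum does not change. So the process stops, at a fan $\Sigma'$ whose generators include those of $\Theta$. By induction on the number of steps, (a) holds, and $\cone(F,R)\in\Sigma'$ whenever $\cone(u,v,R)\in\Sigma$ and $\cone(F)$ is a cone of $\Sigma'$ inside $\sigma$.

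It remains to see that each edge $\cone(y,y')$ of $\Theta$ belongs to $\Sigma'$. For this it suffices to show that, at every stage, it lies in a single edge of the current fan. Suppose that it lies in $\cone(p,q)$ and has $p+q$ in its relative interior. Then $p+q=\alpha y+\beta y'$ with positive integers $\alpha,\beta$. Since $y$ and $y'$ are non-zero combinations of $p$ and $q$ with non-negative integer coefficients, this forces $\{y,y'\}=\{p,q\}$. In that case $\cone(p,q)$ has no generator of $\Theta$ in its relative interior, so it is not subdivided.
\end{proof}

\subsection{The $g$-vector fan}

Let $\Lambda$ be a basic finite-dimensional algebra over an arbitrary field $K$, with indecomposable projective left modules $P_1,\dots,P_n$. We identify $K_0(\proj\Lambda)$ with $\Z^n$ by sending $[P_i]$ to the standard basis vector $e_i$. A \emph{two-term complex} is a map $T=(P^{-1}\to P^0)$ in $\proj\Lambda$, and its \emph{$g$-vector} is $g(T)=[P^0]-[P^{-1}]$. It is \emph{minimal} if its image lies in $\rad P^0$, and \emph{presilting} if $\Hom(T,T[1])=0$ in the homotopy category.

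A \emph{support $\tau$-rigid object} is an object $U=M\amalg P[1]$, not necessarily basic, where $M$ is a module with $\Hom(M,\tau M)=0$ and $P$ is a projective module with $\Hom(P,M)=0$. Let $T_U$ be the direct sum of a minimal projective presentation of $M$ and the complex $P\to0$, and put $g(U)=g(T_U)$. We need the following facts.

\begin{theorem}\label{thm:facts}
\begin{itemize}
\item[(a)] \cite[Sect.~3]{air} Up to isomorphism, the minimal two-term presilting complexes are the complexes $T_U$. The indecomposable summands of $T_U$ are the $T_V$ with $V$ an indecomposable summand of $U$.
\item[(b)] \cite[Sect.~5]{air}, \cite[Sect.~6]{dij} Non-isomorphic indecomposable support $\tau$-rigid objects have different $g$-vectors. For each support $\tau$-rigid object $U$, the $g$-vectors of its indecomposable summands are the generators of a cone $C(U)$. These cones form a fan $\Sigma(\Lambda)$.
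\item[(c)] \cite{dij}, \cite[Thm.~4.7]{asai} If $\Lambda$ is $\tau$-tilting finite, then $\Sigma(\Lambda)$ is complete.
\item[(d)] \cite[Sect.~4]{dij} The algebra $\Lambda$ is $\tau$-tilting finite if and only if it has finitely many bricks, and then the bricks are in bijection with the indecomposable $\tau$-rigid modules.
\end{itemize}
\end{theorem}

By (d), factor algebras of $\tau$-tilting finite algebras are $\tau$-tilting finite. If $I\subseteq\rad\Lambda$ is an ideal, we identify $K_0(\proj\Lambda/I)$ with $\Z^n$ using the modules $P_i/IP_i$. In particular, $\Sigma(\Lambda/\rad\Lambda)$ is the orthant fan.

\section{Bimodule problems}\label{sec:bimodule}

All categories in this section are $K$-linear and Hom-finite. For a Krull--Schmidt category $\C$, we fix a set $\ind\C$ of representatives of its indecomposable objects. The \emph{support} $\supp X$ of an object $X$ is the set of those $a\in\ind\C$ which are isomorphic to summands of $X$. We will use the following observation twice.

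\begin{remark}\label{rem:full}
Let $\Phi$ be a full $K$-linear functor between Krull--Schmidt categories, and suppose that every endomorphism killed by $\Phi$ is nilpotent. If $x$ is indecomposable, then so is $\Phi x$, since $\End(\Phi x)$ is a non-zero factor of a local algebra. If $\Phi x\cong\Phi y$, then $x\cong y$, since lifts $\varphi,\psi$ of mutually inverse isomorphisms make $1-\psi\varphi$ and $1-\varphi\psi$ nilpotent.
\end{remark}

\subsection{Representations}

\begin{definition}
A \emph{bimodule problem} is a triple $\B=(\C,\M,d)$, where
\begin{itemize}
\item $\C$ is a Krull--Schmidt category with $\ind\C$ finite;
\item $\M$ is a $\C$-bimodule, that is, a $K$-bilinear functor $\C^{\mathrm{op}}\times\C\to\mods K$;
\item $d$ is a family of linear maps $\C(X,Y)\to\M(X,Y)$ with $d(\psi\varphi)=\psi\, d(\varphi)+d(\psi)\,\varphi$.
\end{itemize}
A \emph{representation} of $\B$ is a pair $x=(X,m)$ with $X\in\C$ and $m\in\M(X,X)$. We call $X$ its \emph{underlying object}. Given a second representation $y=(Y,m')$, define
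\[
\delta=\delta_{x,y}\colon\C(X,Y)\to\M(X,Y),\qquad \delta(\varphi)=\varphi m-m'\varphi+d(\varphi).
\]
The \emph{morphisms} $x\to y$ are the elements of the kernel of $\delta_{x,y}$. We say that $x$ is \emph{rigid} if $\delta_{x,x}$ is surjective.
\end{definition}

For any three representations, the definition gives
\begin{equation}\label{eq:leibniz}
\delta(\psi\varphi)=\psi\,\delta(\varphi)+\delta(\psi)\,\varphi .
\end{equation}
Hence $\delta(1)=0$, and the representations form a category $\Rep\B$. It also follows from~\eqref{eq:leibniz} that a morphism which is invertible in $\C$ is invertible in $\Rep\B$, and that $\delta$ commutes with composition by morphisms of $\Rep\B$.

\begin{lemma}
The category $\Rep\B$ is Krull--Schmidt, and direct summands of rigid representations are rigid.
\end{lemma}

\begin{proof}
Let $(X_i,m_i)$ be finitely many representations, and let $X=\coprod X_i$ with inclusions $\iota_i$ and projections $\pi_i$. Put $m=\sum_i(\iota_im_i+d(\iota_i))\pi_i$. Then $\delta(\iota_i)=0$, and $\delta(\pi_j)\iota_i=\delta(\pi_j\iota_i)=0$ for all $i$, so $\delta(\pi_j)=0$. Thus $(X,m)$ is the direct sum of the $(X_i,m_i)$.

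Let $e$ be an idempotent endomorphism of a representation $(X,m)$. In $\C$, write $e=\iota\pi$ with $\pi\iota=1_Y$, and equip $Y$ with $\pi(m\iota-d(\iota))$. Then $\pi\delta(\iota)=0$, so $\delta(\iota)=\delta(e\iota)=\iota\pi\delta(\iota)=0$. Now $0=\delta(e)=\iota\delta(\pi)$ gives $\delta(\pi)=0$. So idempotents split, and the Hom-finite category $\Rep\B$ is Krull--Schmidt. Finally, if $y$ is a summand of $x$, then the linear map $\delta_{y,y}$ is a summand of $\delta_{x,x}$.
\end{proof}

\begin{example}\label{ex:complexes}
Let $\C=\proj\Lambda\times\proj\Lambda$, let
\[
\M\big((P^{-1},P^0),(Q^{-1},Q^0)\big)=\Hom_\Lambda(P^{-1},Q^0),
\]
and let $d=0$. We denote this bimodule problem by $\B_\Lambda$. Its representations are the two-term complexes, and its morphisms are the chain maps. The cokernel of $\delta_{T,T'}$ is $\Hom(T,T'[1])$, so rigid means presilting.
\end{example}

\subsection{Reduction}

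Let $\N\subseteq\M$ be a sub-bimodule. Then $\B/\N:=(\C,\M/\N,\overline d)$ is a bimodule problem, and every representation $x=(X,m)$ of $\B$ has an image $\overline x=(X,\overline m)$ in $\Rep(\B/\N)$. If $x$ is rigid, then so is $\overline x$.

\begin{lemma}\label{lem:reduction}
Let $\C'=\add z$ for some $z\in\Rep(\B/\N)$. Then there are a bimodule problem $\B'=(\C',\M',d')$ and a fully faithful $K$-linear functor $F\colon\Rep\B'\to\Rep\B$ with the following properties.
\begin{itemize}
\item[(a)] If $\xi,\eta\in\C'$ have underlying objects $X,Y\in\C$, then $\M'(\xi,\eta)=\N(X,Y)$.
\item[(b)] On underlying objects and on morphisms, $F$ acts as the forgetful functor $\C'\to\C$.
\item[(c)] If $x\in\Rep\B$ and $\overline x\in\C'$, then $x=Fx'$ for a representation $x'$ with underlying object $\overline x$. If $x$ is rigid, then so is $x'$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\M'$ by (a). For each $\xi=(X,\overline m)$ in $\C'$, choose a lift $m_\xi\in\M(X,X)$ of $\overline m$. For $\varphi\in\C'(\xi,\eta)$ put
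\[
d'(\varphi)=\varphi m_\xi-m_\eta\varphi+d(\varphi).
\]
This lies in $\N(X,Y)$ because $\varphi$ is a morphism in $\Rep(\B/\N)$, and $d'$ satisfies the Leibniz rule by~\eqref{eq:leibniz}. Set $F(\xi,\nu)=(X,m_\xi+\nu)$.

Let $x'=(\xi,\nu)$ and $y'=(\eta,\nu')$ be representations of $\B'$, and write $\delta=\delta_{Fx',Fy'}$. By construction, $\C'(\xi,\eta)=\delta^{-1}(\N(X,Y))$, and $\delta_{x',y'}$ is the restriction
\[
\delta\colon\delta^{-1}(\N(X,Y))\to\N(X,Y).
\]
The two maps have the same kernel, so $F$ is a fully faithful functor. If $\delta$ is surjective, then so is this restriction. For $x=(X,m)$ as in (c), we take $x'=(\overline x,m-m_{\overline x})$.
\end{proof}

\subsection{Simple bimodules}

Suppose in this subsection that $\M$ is a simple bimodule. Since $\ind\C$ is finite, the radical of $\C$ is nilpotent, so it annihilates $\M$ on both sides. Thus $\M$ is a simple bimodule over the semisimple category $\C/\rad\C$. In particular, there is exactly one ordered pair $(a,b)$ in $\ind\C$ with $\M(a,b)\ne0$. For $c\in\ind\C$, let $D_c$ be the division algebra $\End(c)/\rad\End(c)$, and let $\hat c$ be the indecomposable representation $(c,0)$.

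\begin{lemma}\label{lem:simple}
With this notation, the following hold.
\begin{itemize}
\item[(a)] If $d(\rad\C)\ne0$, then every representation is a direct sum of objects $\hat c$.
\item[(b)] If $d(\rad\C)=0$ and $a=b$, then $a\notin\supp X$ for every rigid representation $(X,m)$.
\item[(c)] Suppose that $d(\rad\C)=0$ and $a\ne b$. Then every representation is the direct sum of objects $\hat c$ with $c\ne a,b$ and a representation $y$ with underlying object of the form $a^p\amalg b^q$. Write $[y]=(p,q)$. There is a fan $\Theta_{a,b}$ in $\R^2$ such that, for each rigid $y$ of this form, the vectors $[y']$ of its indecomposable summands are the generators of a cone of $\Theta_{a,b}$. An indecomposable rigid $y$ is determined up to isomorphism by $[y]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For a radical morphism $\rho$, the Leibniz rule gives $d(\psi\rho\varphi)=\psi\,d(\rho)\,\varphi$, since radical morphisms annihilate $\M$. So $d(\rad\C)$ is a non-zero sub-bimodule, and hence equals $\M$. Given representations $(X,m)$ and $(X,m')$, choose $\rho\in\rad(X,X)$ with $d(\rho)=m'-m$. Then $\delta(1+\rho)=m-m'+d(\rho)=0$, so $1+\rho$ is an isomorphism between them. A representation is therefore determined by its underlying object.

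(b) Let $x=(X,m)$ with $X=a^p\amalg X'$, where $p\ge1$ and $a\notin\supp X'$. Let $e$ and $e'=1-e$ be the corresponding idempotents in $\C(X,X)$. The map $\delta=\delta_{x,x}$ vanishes on $\rad(X,X)$, which contains all maps between $a^p$ and $X'$. As $e'$ annihilates $\M(X,X)$ on both sides, for $\varphi=e'\varphi e'$ we get $\delta(\varphi)=e'\delta(\varphi)+\delta(e')\varphi=0$. In particular $\delta(e)=\delta(1)-\delta(e')=0$. So $\delta$ factors through the algebra of $p\times p$ matrices over $D_a$ and kills its identity element. Hence
\[
\dim_K\operatorname{Im}\delta<p^2\dim_KD_a\le p^2\dim_K\M(a,a)=\dim_K\M(X,X),
\]
and $x$ is not rigid.

(c) The map $d$ vanishes on $\C(c,c')$ for all $c,c'\in\ind\C$. Indeed, its target is zero unless $(c,c')=(a,b)$, and all maps $a\to b$ are radical. For each $X\in\C$, choose $o_X\in\M(X,X)$ such that $(X,o_X)$ is a direct sum of objects $\hat c$. Between two such representations $\delta$ is zero. So for $x=(X,m)$ and $y=(Y,m')$ we have
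\[
\delta_{x,y}(\varphi)=\varphi(m-o_X)-(m'-o_Y)\varphi .
\]
After replacing each $m$ by $m-o_X$, we may therefore assume that $d=0$. If $X=a^p\amalg b^q\amalg X'$ with $a,b\notin\supp X'$, then $\M(X,X)=\M(a^p,b^q)$. This gives the claimed decomposition.

Let $H$ be the triangular matrix algebra whose indecomposable projective modules $Q_a$ and $Q_b$ satisfy
\[
\End(Q_a)=D_a,\qquad \End(Q_b)=D_b,\qquad \Hom(Q_a,Q_b)=\M(a,b),\qquad \Hom(Q_b,Q_a)=0.
\]
A representation $y$ with $[y]=(p,q)$ is the same thing as a two-term complex $\Phi y=(Q_a^p\to Q_b^q)$ over $H$. This complex is minimal and has $g$-vector $(-p,q)$. The map $\delta_{y,y'}$ is reduction modulo $\rad\C$ followed by the map $\delta_{\Phi y,\Phi y'}$ of $\B_H$. Hence $y$ is rigid if and only if $\Phi y$ is presilting, and $\Phi$ is a functor as in Remark~\ref{rem:full}. The remaining claims follow from Theorem~\ref{thm:facts}(a,b) for $H$, with $\Theta_{a,b}$ obtained from $\Sigma(H)$ by changing the sign of the first coordinate.
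\end{proof}

\section{Constructing the \texorpdfstring{$g$}{g}-vector fan}\label{sec:main}

\subsection{Simultaneous reduction}

The following definition describes the information that we carry through the reductions.

\begin{definition}\label{def:adapted}
An \emph{adapted system} consists of a bimodule problem $\B=(\C,\M,d)$, rigid representations $x_i=(X_i,m_i)$ for $1\le i\le r$, a fan $\Sigma$ in $\R^n$, and a function $g$ from the isomorphism classes of objects of $\C$ to $\Z^n$, additive on direct sums, such that:
\begin{itemize}
\item[(A1)] $\C=\add X$, where $X=X_1\amalg\dots\amalg X_r$;
\item[(A2)] $g$ is injective on $\ind\C$;
\item[(A3)] for each $i$, the vectors $g(c)$ with $c\in\supp X_i$ are the generators of a cone of $\Sigma$.
\end{itemize}
The \emph{size} of the system is $\dim_K\M(X,X)$. For a representation $y=(Y,m)$, we write $g(y)=g(Y)$.
\end{definition}

Note that the direct sum of the $x_i$ is not required to be rigid.

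\begin{proposition}\label{prop:main}
For every adapted system there is a fan $\Sigma'$, obtained from $\Sigma$ by edge subdivisions, with the following property. For each $i$, the vectors $g(y)$, with $y$ an indecomposable summand of $x_i$, are the generators of a cone of $\Sigma'$.
\end{proposition}

\begin{proof}
We use induction on the size. If it is zero, then $\M=0$ by (A1). So $\Rep\B=\C$, and $\Sigma'=\Sigma$ works by (A3).

Otherwise, choose a maximal proper sub-bimodule $\N\subsetneq\M$, and let $(a,b)$ be the pair with $(\M/\N)(a,b)\ne0$. Apply Lemma~\ref{lem:reduction} with
\[
\C'=\add(\overline x_1\amalg\dots\amalg\overline x_r).
\]
We obtain a bimodule problem $\B'$ and rigid representations $x_i'$ with underlying objects $\overline x_i$, such that $Fx_i'=x_i$. The function $g$ is defined on $\C'$ by passing to underlying objects. These data satisfy (A1), and their size $\dim_K\N(X,X)$ is smaller than before. Since $F$ is fully faithful and preserves $g$, the indecomposable summands of $x_i'$ and of $x_i$ have the same vectors $g(y)$. By induction, it thus suffices to verify (A2) for $\C'$, and to verify (A3) for the objects $\overline x_i$ and some fan $\Sigma_1$ obtained from $\Sigma$ by edge subdivisions.

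We apply Lemma~\ref{lem:simple} to $\B/\N$. Each $\overline x_i$ is rigid, and $a\in\supp X_i$ for some $i$ by (A1). So we are not in case (b) of that lemma. There remain two possibilities.

\smallskip
\noindent{\bf Case I:} We are in case (a), or we are in case (c) and no $\supp X_i$ contains both $a$ and $b$. Then each $\overline x_i$ is a direct sum of objects $\hat c$; in the second situation this holds because $(\M/\N)(X_i,X_i)=0$. Since $g(\hat c)=g(c)$, conditions (A2) and (A3) hold with $\Sigma_1=\Sigma$.

\smallskip
\noindent{\bf Case II:} We are in case (c), and some $\supp X_i$ contains both $a$ and $b$. By (A2) and (A3), $\sigma=\cone(g(a),g(b))$ is an edge of $\Sigma$. Write each $\overline x_i$ as the direct sum of objects $\hat c$ with $c\ne a,b$ and a rigid representation $y_i$ with underlying object in $\add(a\amalg b)$. The map $(p,q)\mapsto p\,g(a)+q\,g(b)$ identifies $\Z^2$ with the lattice in the plane spanned by $\sigma$, and it sends $[y]$ to $g(y)$. By Lemma~\ref{lem:simple}(c), the vectors $g(y)$ of the indecomposable summands of $y_i$ are therefore the generators of a cone $\theta_i\subseteq\sigma$. Moreover, the $\theta_i$ and their faces form a finite fan $\Theta$. Let $\Sigma_1$ be the fan obtained by applying Lemma~\ref{lem:euclid} to $\sigma$ and $\Theta$.

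We check (A2). An indecomposable object of $\C'$ is either of the form $\hat c$, or a summand $y$ of some $y_i$ with $[y]=(p,q)$ and $p,q\ge1$. Objects of the first kind have distinct vectors, and these are generators of $\Sigma$. Objects of the second kind have distinct vectors by Lemma~\ref{lem:simple}(c). These lie in the relative interior of $\sigma$, so they are not generators of $\Sigma$.

We check (A3). Suppose that $\supp X_i$ does not contain both $a$ and $b$. Then the indecomposable summands of $\overline x_i$ are the $\hat c$ with $c\in\supp X_i$. By (A2) for $\C$, the cone of $\Sigma$ which they span does not have $\sigma$ as a face. It belongs to $\Sigma_1$ by Lemma~\ref{lem:euclid}(a). Now suppose that $a,b\in\supp X_i$, and let $R$ be the set of vectors $g(c)$ with $c\in\supp X_i\setminus\{a,b\}$. Then $\cone(g(a),g(b),R)\in\Sigma$. The vectors of the indecomposable summands of $\overline x_i$ are the generators of $\theta_i$ together with $R$, and these are the generators of a cone of $\Sigma_1$ by Lemma~\ref{lem:euclid}(b).
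\end{proof}

\subsection{The main theorems}

Theorem~\ref{thm:general_intro} is the case $I=\rad\Lambda$ of the following result.

\begin{theorem}\label{thm:general}
Let $\Lambda$ be a finite-dimensional algebra, and let $I\subseteq\rad\Lambda$ be an ideal such that $\Lambda/I$ is $\tau$-tilting finite. Let $U_1,\dots,U_r$ be support $\tau$-rigid objects over $\Lambda$. Then there is a fan, obtained from $\Sigma(\Lambda/I)$ by edge subdivisions, which has $C(U_1),\dots,C(U_r)$ among its cones.
\end{theorem}

\begin{proof}
The complexes $T_i=T_{U_i}$ are rigid representations of the problem $\B_\Lambda$ of Example~\ref{ex:complexes}. Let $\N$ be the sub-bimodule consisting of the maps $P^{-1}\to Q^0$ with image in $IQ^0$. Apply Lemma~\ref{lem:reduction} with $\C'=\add(\overline T_1\amalg\dots\amalg\overline T_r)$. This gives a bimodule problem $\B'$ and rigid representations $x_i$, with underlying objects $\overline T_i$, such that $Fx_i=T_i$. For an object of $\C'$ with underlying pair $(P^{-1},P^0)$, let $g$ take the value $[P^0]-[P^{-1}]$. We claim that these data, together with $\Sigma(\Lambda/I)$, form an adapted system.

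Condition (A1) holds by construction. The quotient bimodule $\M/\N$ takes the values
\[
\Hom_{\Lambda/I}(P^{-1}/IP^{-1},\,Q^0/IQ^0).
\]
So reduction modulo $I$ defines a functor $\Phi\colon\Rep(\B_\Lambda/\N)\to\Rep\B_{\Lambda/I}$ which preserves $g$ and rigidity. It is full because maps between projective modules lift, and the endomorphisms it kills are nilpotent because $I$ is nilpotent. Each $\Phi\overline T_i=T_i/IT_i$ is a minimal presilting complex. Conditions (A2) and (A3) now follow from Remark~\ref{rem:full} and Theorem~\ref{thm:facts}(a,b) for $\Lambda/I$.

Since $F$ is fully faithful, it matches the indecomposable summands of $x_i$ with those of $T_i$. The $g$-vectors of the latter are the generators of $C(U_i)$. So the theorem follows from Proposition~\ref{prop:main}.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:finite_intro}]\label{thm:finite}
Let $\Lambda$ be $\tau$-tilting finite, and let $I\subseteq\rad\Lambda$ be an ideal. Then $\Sigma(\Lambda)$ is obtained from $\Sigma(\Lambda/I)$ by edge subdivisions. In particular, it is obtained from the orthant fan by edge subdivisions.
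\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:general} to the list of all basic support $\tau$-rigid objects. The resulting fan contains every cone of the complete fan $\Sigma(\Lambda)$. Distinct cones of a fan have disjoint relative interiors, so it contains no other cones.
\end{proof}

\begin{remark}
The orthant fan is the normal fan of a cube. An edge subdivision of the normal fan of a simple polytope is realised by cutting off the corresponding face of codimension two. Thus $\Sigma(\Lambda)$ is the normal fan of a $2$-truncated cube, and we recover the polytopality proved in~\cite{fei,ahikm1}.
\end{remark}

Theorem~\ref{thm:general} already has content for a single cone; see Example~\ref{ex:matrix}.

\begin{corollary}\label{cor:matrix}
Let $U$ be a basic support $\tau$-tilting object over any finite-dimensional algebra. Let $G$ be the matrix whose columns are the $g$-vectors of its indecomposable summands. Up to the order of its columns, $G$ is obtained from a diagonal matrix with entries $\pm1$ by repeatedly adding one column to another.
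\end{corollary}

\begin{proof}
Each new maximal cone created by an edge subdivision arises from an old one by adding one generator to another. Now use Theorem~\ref{thm:general} with $r=1$ and $I=\rad\Lambda$.
\end{proof}

\subsection{Subdivisions as extensions}

For a generator $w$ of $\Sigma(\Lambda)$, let $T(w)$ be the indecomposable minimal presilting complex with $g$-vector $w$. Edge subdivisions never remove generators, so in Theorem~\ref{thm:finite} all generators of the intermediate fans are generators of $\Sigma(\Lambda)$.

\begin{theorem}\label{thm:triangles}
Suppose that $K$ is algebraically closed and that $\Lambda$ is $\tau$-tilting finite. Then the subdivisions in Theorem~\ref{thm:finite} can be chosen so that, for each subdivided edge $\cone(u,v)$, and after possibly exchanging $u$ and $v$, there is a triangle
\[
T(v)\to T(u+v)\to T(u)\to T(v)[1].
\]
\end{theorem}

\begin{proof}
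We take the subdivisions constructed above. Each stage of the induction is an adapted system. It comes with a functor $\widetilde F\colon\Rep\B\to\Rep\B_\Lambda$, the composite of the functors from Lemma~\ref{lem:reduction}.

We first claim that $\widetilde F(c,m)\cong T(g(c))$ whenever $c\in\C$ is indecomposable. The complex $T(g(c))$ belongs to our list, so it is isomorphic to some $\widetilde Fx_i$. Then $g(X_i)=g(c)$, and (A2) and (A3) give $X_i\cong c$. At the last stage $\M=0$, so $(c,m)\cong x_i$ and the claim holds. At an earlier stage, Lemma~\ref{lem:simple}(a,c) shows that the images of $(c,m)$ and $x_i$ in $\Rep(\B/\N)$ are both isomorphic to $\hat c$, and so lie in $\C'$. By Lemma~\ref{lem:reduction}(c), the representation $(c,m)$ comes from a representation of the next stage with indecomposable underlying object. The claim follows by descending induction.

Now consider a stage at which a subdivision occurs, so that we are in Case II. Since $K$ is algebraically closed, $D_a=D_b=K$ and $(\M/\N)(a,b)$ is one-dimensional. Thus $H$ is a path algebra of type $A_2$. The only indecomposable $y$ for which both entries of $[y]$ are positive is given by a non-zero map $Q_a\to Q_b$. So exactly one subdivision takes place, at $\cone(g(a),g(b))$, and this $y$ lies in $\C'$.

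Choose $\mu\in\M(a,b)\setminus\N(a,b)$. Let $(a\amalg b,m)$ be the direct sum of $(a,0)$ and $(b,0)$ in $\Rep\B$, with inclusion $\iota$ of $b$ and projection $\pi$ onto $a$. Put $x=(a\amalg b,\,m+\iota\mu\pi)$. Since $\pi\iota=0$, we have morphisms
\[
(b,0)\xrightarrow{\ \iota\ }x\xrightarrow{\ \pi\ }(a,0),
\]
and this sequence is split exact on underlying objects. By Lemma~\ref{lem:reduction}(b), its image under $\widetilde F$ is a degreewise split exact sequence of complexes, so it gives a triangle. As $\overline x\cong y$, the representation $x$ comes from a representation of the next stage with indecomposable underlying object. The claim now identifies the three terms as $T(g(b))$, $T(g(a)+g(b))$ and $T(g(a))$.
\end{proof}

\section{Counting \texorpdfstring{$\tau$}{tau}-perpendicular categories}\label{sec:counting}

\subsection{The graph of a sequence of subdivisions}

Let $\Sigma$ be a finite complete fan in $\R^n$, regarded as a simplicial complex. The \emph{link} $\lk F$ of a face $F$ consists of the faces $G$ disjoint from $F$ with $F\cup G\in\Sigma$. We put
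\[
h_F(t)=\sum_{G\in\lk F}t^{|G|}(1-t)^{n-|F|-|G|},\qquad
\gamma_F=\frac{h_F(t)}{(1+t)^{n-|F|}},\qquad s=\frac{t}{(1+t)^2}.
\]
Thus $h_F$ is the $h$-polynomial of $\lk F$, and $h_\emptyset$ is that of $\Sigma$. The coefficients of $\gamma_\emptyset$, as a polynomial in $s$, form the \emph{$\gamma$-vector} of $\Sigma$.

A complex is \emph{flag} if every set of pairwise adjacent vertices is a face. The orthant fan is flag, and subdividing an edge $\{u,v\}$ preserves this property. Indeed, a clique of the new complex does not contain both $u$ and $v$, and replacing $u+v$, if it occurs, by $u$ and $v$ turns it into a clique of the old complex.

The next result is due to Aisbett and Volodin~\cite{av}. We include a proof because we need the statement for all links.

\begin{proposition}\label{prop:graph}
To each sequence of edge subdivisions leading from the orthant fan to a fan $\Sigma$, one can attach a graph $\Gamma$ on the set of inserted generators, and a set $V(F)$ of vertices of $\Gamma$ for each face $F$ of $\Sigma$, such that $V(\emptyset)$ contains all vertices and
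\begin{equation}\label{eq:cliques}
\gamma_F=\sum_{Q}s^{|Q|},
\end{equation}
where $Q$ runs through the cliques of $\Gamma$ contained in $V(F)$, including the empty one. The graph attached to an initial part of the sequence is an induced subgraph of $\Gamma$.
\end{proposition}

\begin{proof}
We define sets $V(x)$ for the generators $x$, and put $V(F)=\bigcap_{x\in F}V(x)$ for $F\ne\emptyset$. For the orthant fan every $\gamma_F$ equals $1$, and we take $\Gamma$ to be empty.

Suppose that the data are given for $\Sigma$, and subdivide the edge $E=\{u,v\}$ by inserting $w=u+v$. We use primes for the new data. Let $\Gamma'$ be obtained from $\Gamma$ by adding the vertex $w$ and joining it to each element of $V(E)$. Put $V'(w)=V(E)$. For an old generator $x$, put $V'(x)=V(x)\cup\{w\}$ if $x$ is a vertex of $\lk E$, and $V'(x)=V(x)$ otherwise. We verify~\eqref{eq:cliques} for a face $F$ of $\Sigma'$.

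\smallskip
\noindent{\bf Case I:} $F\in\lk E$. Then $\lk'F$ is the subdivision of $\lk F$ at $E$. For each $G\in\lk(F\cup E)$, the face $G\cup\{u,v\}$ is replaced by $G\cup\{u,w\}$, $G\cup\{w,v\}$ and $G\cup\{w\}$. Since $2t^2+t(1-t)-t^2=t$, we get $h'_F=h_F+t\,h_{F\cup E}$, that is, $\gamma'_F=\gamma_F+s\gamma_{F\cup E}$. On the other hand, $V'(F)=V(F)\cup\{w\}$, and the neighbours of $w$ in $V(F)$ form the set $V(F\cup E)$. So both sides of~\eqref{eq:cliques} change by the same amount.

\smallskip
\noindent{\bf Case II:} $w\notin F$ and $F\notin\lk E$. If $F\cup E\notin\Sigma$, then $\lk'F=\lk F$. Otherwise $F$ contains one element of $E$, say $u$, and $\lk'F$ is obtained from $\lk F$ by renaming $v$ as $w$. So $\gamma'_F=\gamma_F$. As $\Sigma$ is flag, some element of $F$ is not a vertex of $\lk E$, and hence $V'(F)=V(F)$.

\smallskip
\noindent{\bf Case III:} $w\in F$. Let $G=F\setminus\{u,v,w\}$. If $F$ meets $E$, then $\lk'F=\lk(G\cup E)$. Otherwise $\lk'F$ is the suspension of $\lk(G\cup E)$, whose $h$-polynomial is $(1+t)h_{G\cup E}$. In both situations $\gamma'_F=\gamma_{G\cup E}$ and $V'(F)=V(G\cup E)$.
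\end{proof}

\subsection{Applications to algebras}

For a support $\tau$-rigid object $U=M\amalg P[1]$, the \emph{$\tau$-perpendicular category} $\J(U)$ consists of the modules $X$ with $\Hom(M\amalg P,X)=0=\Hom(X,\tau M)$. It is equivalent to the module category of a finite-dimensional algebra, and its \emph{rank} is its number of simple objects. We use the following known results.

\begin{theorem}\label{thm:links}
Let $\Lambda$ be $\tau$-tilting finite.
\begin{itemize}
\item[(a)] \cite{jasso,bm,dirrt} Every wide subcategory of $\mods\Lambda$ is $\tau$-perpendicular. The complex of basic support $\tau$-rigid objects of $\J(U)$ is isomorphic to the link of $C(U)$ in $\Sigma(\Lambda)$.
\item[(b)] \cite{ahikm1} The coefficient of $t^i$ in the $h$-polynomial of $\Sigma(\Lambda)$ is the number of semibricks with $i$ elements, or equivalently the number of wide subcategories of rank $i$.
\end{itemize}
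\end{theorem}

So the numbers $\gamma_j(\Lambda)$ from the introduction are the coefficients of $\gamma_\emptyset$ for the fan $\Sigma(\Lambda)$. The corresponding numbers $\gamma_j(\J(U))$ are the coefficients of $\gamma_F$, where $F$ is the set of generators of $C(U)$.

\begin{theorem}[Theorem~\ref{thm:gamma_intro}]\label{thm:gamma}
Let $\Lambda$ be $\tau$-tilting finite.
\begin{itemize}
\item[(a)] There is a graph $\Gamma$, whose vertices are the indecomposable non-projective $\tau$-rigid modules, with exactly $\gamma_j(\Lambda)$ cliques of size $j$ for every $j$.
\item[(b)] For each $\tau$-perpendicular category $\W$, the numbers $\gamma_j(\W)$ count the cliques of an induced subgraph of $\Gamma$. In particular $0\le\gamma_j(\W)\le\gamma_j(\Lambda)$.
\item[(c)] For each ideal $I$ of $\Lambda$, we have $\gamma_j(\Lambda/I)\le\gamma_j(\Lambda)$ for all $j$.
\end{itemize}
\end{theorem}

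\begin{proof}
The generators $\pm e_i$ of the orthant fan are the $g$-vectors of the objects $P_i$ and $P_i[1]$. The other generators of $\Sigma(\Lambda)$ correspond to the indecomposable non-projective $\tau$-rigid modules. So (a) and (b) follow from Theorem~\ref{thm:finite}, Proposition~\ref{prop:graph} and Theorem~\ref{thm:links}.

For (c), suppose first that $I\subseteq\rad\Lambda$. By Theorem~\ref{thm:finite}, we can choose a sequence of subdivisions from the orthant fan to $\Sigma(\Lambda)$ which passes through $\Sigma(\Lambda/I)$. The graph for $\Lambda/I$ is then a subgraph of the graph for $\Lambda$. In general, fix a complete set of primitive orthogonal idempotents, and let $e$ be the sum of those lying in $I$. Then $\Lambda/I$ is the quotient of $\Lambda/\Lambda e\Lambda$ by an ideal inside its radical. Since $\mods(\Lambda/\Lambda e\Lambda)=\J(\Lambda e)$, the claim follows from the first case and (b).
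\end{proof}

\begin{corollary}\label{cor:bounds}
Let $\Lambda$ be $\tau$-tilting finite of rank $n\ge2$, with $m$ non-simple bricks and $N$ basic support $\tau$-tilting modules. Put $d=\lfloor n/2\rfloor$. Then
\[
2^n\Big(1+\frac m4\Big)\ \le\ N\ \le\ 2^n\Big(1+\frac{m}{4d}\Big)^{d}.
\]
The lower bound is attained for all $n$ and $m$, and the upper bound whenever $d$ divides $m$.
\end{corollary}

\begin{proof}
The number of maximal cones is $N=h_\Lambda(1)=2^n\sum_j\gamma_j(\Lambda)4^{-j}$. By Theorem~\ref{thm:facts}(d), the graph $\Gamma$ has $m$ vertices. So $\gamma_0=1$ and $\gamma_1=m$, and the lower bound follows from $\gamma_j\ge0$. Since $h_\Lambda$ is a polynomial, $\gamma_j=0$ for $j>d$, so $\Gamma$ has no clique of size $d+1$. By Zykov's theorem~\cite{zyk}, such a graph on $m$ vertices has at most $\binom dj(m/d)^j$ cliques of size $j$. This gives the upper bound.

For each $k\ge0$ there is a $\tau$-tilting finite algebra $\Lambda_k$ of rank two whose fan has $k+4$ rays~\cite{ahikm2}. It has $k$ non-simple bricks and $k+4$ basic support $\tau$-tilting modules. Under products of algebras, $m$ is additive and $N$ is multiplicative. Hence $\Lambda_m\times K^{n-2}$ attains the lower bound, and $(\Lambda_{m/d})^d\times K^{n-2d}$ attains the upper bound.
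\end{proof}

\subsection{Weyl groups}

Let $W$ be a finite Weyl group of rank $n$. Its \emph{Coxeter fan} is the fan cut out by the reflecting hyperplanes. The $h$-polynomial of this fan is the $W$-Eulerian polynomial $\sum_{w\in W}t^{\operatorname{des}(w)}$, where $\operatorname{des}(w)$ is the number of descents of $w$. Let $\Pi$ be a (generalised) preprojective algebra of the corresponding Dynkin type. Then $\Pi$ is $\tau$-tilting finite, and there is a linear isomorphism taking $\Sigma(\Pi)$ to the Coxeter fan and the positive orthant to the fundamental chamber. This is due to Mizuno~\cite{miz} in the simply laced case; see~\cite{fg,ahikm1} for the general case.

\begin{corollary}[Corollary~\ref{cor:weyl_intro}]\label{cor:weyl}
Let $L$ be an intersection of reflecting hyperplanes of $W$, possibly the whole space. The cones of the Coxeter fan contained in $L$ form a fan which, in suitable coordinates on $L$, is obtained from the orthant fan by edge subdivisions. Its $\gamma$-vector counts the cliques of a graph. In particular, the $W$-permutohedron is a $2$-truncated cube, and the $W$-Eulerian polynomial has a non-negative $\gamma$-vector.
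\end{corollary}

\begin{proof}
Identify the Coxeter fan with $\Sigma(\Pi)$. After applying an element of $W$, we may assume that $L$ is spanned by a face of the fundamental chamber, so that it is a coordinate subspace. Take a sequence of subdivisions as in Theorem~\ref{thm:finite}. A subdivision at an edge not contained in $L$ leaves the cones inside $L$ unchanged. A subdivision at an edge contained in $L$ restricts to an edge subdivision of the fan in $L$. This proves the first statement, and the rest follows from Proposition~\ref{prop:graph}.
\end{proof}

\section{Examples}\label{sec:examples}

We give three examples. The first computes a sequence of subdivisions and its graph. The second shows why Theorem~\ref{thm:general} must allow generators which are not $g$-vectors of $\tau$-rigid objects. The third is a cone which occurs for no algebra.

\begin{example}
Let $\Lambda$ be the path algebra of a linearly oriented quiver of type $A_4$, with $P_4\subset P_3\subset P_2\subset P_1$. The indecomposable non-projective modules are the $P_i/P_j$ with $i<j$, and their $g$-vectors are $w_{ij}=e_i-e_j$. One obtains $\Sigma(\Lambda)$ by subdividing the edges $\cone(e_i,-e_j)$ in the order
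\[
w_{12},\quad w_{23},\quad w_{34},\quad w_{13},\quad w_{24},\quad w_{14}.
\]
The corresponding triangles are $P_i\to P_i/P_j\to P_j[1]\to P_i[1]$. In the construction of Proposition~\ref{prop:graph}, the set $V(E)$ equals $\{w_{12}\}$ when $w_{34}$ is inserted, equals $\{w_{23}\}$ when $w_{14}$ is inserted, and is empty at the other four steps. So $\Gamma$ has six vertices and two disjoint edges, and
\[
h_\Lambda(t)=(1+t)^4+6t(1+t)^2+2t^2=1+10t+20t^2+10t^3+t^4.
\]
There are $42$ basic support $\tau$-tilting modules, and the bounds of Corollary~\ref{cor:bounds} are $40$ and $49$.
\end{example}

\begin{example}
Let $\Lambda$ be the Kronecker algebra, with $\dim_K\Hom(P_2,P_1)=2$. The vectors $(k+1,-k)$ for $k\ge0$ are $g$-vectors of preprojective modules. To reach them, one first inserts $(1,-1)$, and then repeatedly subdivides the edge joining $(1,-1)$ to the most recent of these vectors. The vector $(1,-1)$ does not lie in any cone of $\Sigma(\Lambda)$, but no sequence of edge subdivisions can reach $(2,-1)$ without inserting it.
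\end{example}

\begin{example}\label{ex:matrix}
The vectors $(1,1,-1)$, $(0,2,-1)$ and $(3,0,-2)$ form a basis of $\Z^3$ and lie in a common orthant. They therefore pass the usual tests of unimodularity and sign-coherence. However, no difference of two of them lies in this orthant, so there is no possible last column operation in Corollary~\ref{cor:matrix}. Hence they are not the $g$-vectors of the summands of a support $\tau$-tilting object over any finite-dimensional algebra.
\end{example}

\begin{thebibliography}{99}

\bibitem{air}
T.~Adachi, O.~Iyama and I.~Reiten, \emph{$\tau$-tilting theory}, Compos. Math. 150 (2014), no.~3, 415--452.

\bibitem{av}
N.~Aisbett and V.~Volodin, \emph{Geometric realization of $\gamma$-vectors of subdivided cross polytopes}, Electron. J. Combin. 27 (2020), no.~2.

\bibitem{ahikm1}
T.~Aoki, A.~Higashitani, O.~Iyama, R.~Kase and Y.~Mizuno, \emph{Fans and polytopes in tilting theory I: Foundations}, arXiv:2203.15213.

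\bibitem{ahikm2}
T.~Aoki, A.~Higashitani, O.~Iyama, R.~Kase and Y.~Mizuno, \emph{Fans and polytopes in tilting theory II: $g$-fans of rank $2$}, arXiv:2301.01498.

\bibitem{asai}
S.~Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. 381 (2021), 107615.

\bibitem{ath}
C.~A.~Athanasiadis, \emph{Gamma-positivity in combinatorics and geometry}, S\'em. Lothar. Combin. 77 (2018), Art.~B77i.

\bibitem{bp}
R.~Bautista and E.~P\'erez, \emph{On modules and complexes without self-extensions}, Comm. Algebra 34 (2006).

\bibitem{bhm}
A.~B.~Buan, E.~J.~Hanson and B.~R.~Marsh, \emph{Mutation of $\tau$-exceptional pairs and sequences}, arXiv preprint, 2024.

\bibitem{bm}
A.~B.~Buan and B.~R.~Marsh, \emph{$\tau$-exceptional sequences}, J. Algebra 585 (2021), 36--68.

\bibitem{bv}
V.~M.~Buchstaber and V.~D.~Volodin, \emph{Combinatorial $2$-truncated cubes and applications}, Associahedra, Tamari lattices and related structures, Progr. Math. 299, Birkh\"auser, Basel, 2012, 161--186.

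\bibitem{cb}
W.~Crawley-Boevey, \emph{Matrix problems and Drozd's theorem}, Topics in algebra, Part 1, Banach Center Publ. 26, PWN, Warsaw, 1990, 199--222.

\bibitem{dij}
L.~Demonet, O.~Iyama and G.~Jasso, \emph{$\tau$-tilting finite algebras, bricks, and $g$-vectors}, Int. Math. Res. Not. IMRN 2019, no.~3, 852--892.

\bibitem{dirrt}
L.~Demonet, O.~Iyama, N.~Reading, I.~Reiten and H.~Thomas, \emph{Lattice theory of torsion classes: Beyond $\tau$-tilting theory}, Trans. Amer. Math. Soc. Ser. B 10 (2023), 542--612.

\bibitem{dro}
Yu.~A.~Drozd, \emph{Tame and wild matrix problems}, Representation theory II, Lecture Notes in Math. 832, Springer, Berlin, 1980, 242--258.

\bibitem{fei}
J.~Fei, \emph{Combinatorics of $F$-polynomials}, Int. Math. Res. Not. IMRN 2023, no.~9.

\bibitem{fg}
C.~Fu and S.~Geng, \emph{Tilting modules and support $\tau$-tilting modules over preprojective algebras associated with symmetrizable Cartan matrices}, Algebr. Represent. Theory 22 (2019), 1239--1260.

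\bibitem{gal}
\'S.~R.~Gal, \emph{Real root conjecture fails for five- and higher-dimensional spheres}, Discrete Comput. Geom. 34 (2005), no.~2, 269--284.

\bibitem{gor}
M.~Gorsky, \emph{Subword complexes and $2$-truncated cubes}, Russian Math. Surveys 69 (2014), no.~3.

\bibitem{jasso}
G.~Jasso, \emph{Reduction of $\tau$-tilting modules and torsion pairs}, Int. Math. Res. Not. IMRN 2015, no.~16, 7190--7237.

\bibitem{lr}
N.~C.~Leung and V.~Reiner, \emph{The signature of a toric variety}, Duke Math. J. 111 (2002), no.~2, 253--286.

\bibitem{miz}
Y.~Mizuno, \emph{Classifying $\tau$-tilting modules over preprojective algebras of Dynkin type}, Math. Z. 277 (2014), 665--690.

\bibitem{np}
E.~Nevo and T.~K.~Petersen, \emph{On $\gamma$-vectors satisfying the Kruskal--Katona inequalities}, Discrete Comput. Geom. 45 (2011), no.~3, 503--521.

\bibitem{rin}
C.~M.~Ringel, \emph{Exceptional modules are tree modules}, Linear Algebra Appl. 275/276 (1998), 471--493.

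\bibitem{sch}
A.~Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. (2) 43 (1991), 385--395.

\bibitem{ste}
J.~R.~Stembridge, \emph{Coxeter cones and their $h$-vectors}, Adv. Math. 217 (2008), no.~5, 1935--1961.

\bibitem{zyk}
A.~A.~Zykov, \emph{On some properties of linear complexes}, Mat. Sbornik (N.S.) 24(66) (1949), 163--188.

\end{thebibliography}
\end{document}
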